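# The Levine–Weinberger conjecture in the plane, and $\mu_{k+2}\le\lambda_k$ in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_j$ and $\lambda_j$ be the Neumann and Dirichlet eigenvalues of a bounded open set $\Omega\subset\mathbb R^d$, $d\ge2$. We prove that $\mu_{k+2}\le\lambda_k$ for all $k$, with no assumption on the geometry or topology of $\Omega$. This settles the Levine–Weinberger conjecture in the plane and improves the index shift in Friedlander's inequality in every dimension $d\ge2$. The inequality is strict for Lipschitz domains with connected exterior. The proof reduces the first-order form of the Neumann problem to finite dimensions while preserving its reciprocity law exactly, and then applies a degree argument.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be nonempty, bounded and open. Let $0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the Dirichlet Laplacian. Let $A$ be the Neumann Laplacian, defined by the form $\int_\Omega|\nabla f|^2$ on $H^1(\Omega)$, and let $0=\mu_1\le\mu_2\le\cdots$ be its min–max values. These are its eigenvalues whenever $H^1(\Omega)\subset L^2(\Omega)$ is compact, for instance when $\Omega$ is Lipschitz.

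Payne [11] proved in 1955 that $\mu_{k+2}<\lambda_k$ on smooth convex planar domains. Levine and Weinberger [9] proved
$$\mu_{k+d}\le\lambda_k\qquad(k\ge1)$$
on convex domains in $\mathbb R^d$. The *Levine–Weinberger conjecture* asserts that convexity is unnecessary; see [3], [10, Conjecture 3.2.42] and [17, Conjecture 1.1].

### Previous results

The best results without convexity or curvature assumptions are as follows.

* **General domains, all $k$.** Friedlander [7] proved $\mu_{k+1}\le\lambda_k$ in 1991, and Filonov [4] made it strict.
* **Simply connected planar Lipschitz domains.** Rohleder proved $\mu_{k+2}\le\lambda_k$ in [12] and the strict inequality in [13]. The underlying Hodge-theoretic count loses one unit for each hole [8].
* **The case $k=1$.** Tang and Zhang [17] proved $\mu_3<\lambda_1$ for all planar Lipschitz domains. Filonov proved it for $d\ge3$ (see the introduction of [5]). Both proofs use isoperimetric inequalities for low eigenvalues.
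* **Asymptotic regimes.** Larger shifts are known for large $k$ on wide classes of domains [6, 15], and for $k=1,2$ when $d$ is large [5].

Thus $\mu_{k+2}\le\lambda_k$ for all $k$ was open for planar domains with holes, and for general domains in each dimension $d\ge3$.

### New results

**Theorem A.** *For every nonempty bounded open set $\Omega\subset\mathbb R^d$, $d\ge2$, and every $k\ge1$,*
$$\mu_{k+2}\le\lambda_k .$$
*In particular, the Levine–Weinberger conjecture holds for $d=2$.*

**Theorem B.** *If $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded connected Lipschitz domain and $\mathbb R^d\setminus\overline\Omega$ is connected, then $\mu_{k+2}<\lambda_k$ for every $k\ge1$.*

The shift $2$ is optimal in the plane, since $\mu_4>\lambda_1$ for a disc. Theorem B extends the main theorem of [13] to all dimensions. For $d\ge3$ we do not reach the conjectured shift $d$. We also do not decide whether Theorem A is always strict.

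### Method and sources

We take the viewpoint of reciprocity from Stern and Zampa [16]. They write elliptic equations as first-order systems for the Hodge–Dirac operator, whose solutions obey a multisymplectic conservation law. With sources, this law is a reciprocity identity. They show that suitable finite-dimensional reductions preserve the law exactly, and that it extends across interfaces when the normal flux is single-valued.

Our reduction resembles theirs, although we need no theorem from [16]. Here the interface is $\partial\Omega$, across which a Neumann flux extended by zero has single-valued normal component. We test it against complex exponentials and eliminate the high Neumann modes in a way that preserves reciprocity exactly (Section 2).

If Theorem A failed, this reduction would turn certain Dirac-type operators into invertible matrices (Section 3). These matrices depend on a parameter in a ball and have degree $\pm k$ on its boundary, which is impossible (Sections 4 and 5).

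Exponential trial functions come from [4, 7]. In the plane, condition (a) of Section 3 at $\xi=0$ is the div–curl identity used by Rohleder [12]. The function $s_\xi$ below comes from the automorphisms of the complex unit ball [14, §2.2]. The only substantial outside input is Bott's theorem, and the planar case does not need it.

## 2. A reduction that preserves reciprocity

Functions are complex-valued, and inner products are linear in the first slot. For $a,b\in\mathbb C^d$ we write $a\cdot b=\sum a_ib_i$, without conjugation, and $|a|^2=a\cdot\bar a$. Put $D=-i\nabla$.

Elements of $L^2(\Omega)$ are extended by zero. Their Fourier transforms
$$\hat f(\zeta)=(2\pi)^{-d/2}\int_\Omega f(x)e^{-i\zeta\cdot x}\,dx$$
are entire functions of $\zeta\in\mathbb C^d$. The letter $\eta$ always denotes a real frequency.

Fix $k$ and rescale $\Omega$ so that $\lambda_k=1$. Let $V\subset H_0^1(\Omega)$ be the span of the first $k$ Dirichlet eigenfunctions. For $u\in V$ we have $\widehat{Du}(\zeta)=\zeta\,\hat u(\zeta)$ and
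$$\int_{\mathbb R^d}(1-|\eta|^2)\,|\hat u(\eta)|^2\,d\eta=\|u\|^2-\|\nabla u\|^2\ge0. \tag{1}$$

**In Sections 2–5 we assume, for a contradiction, that $\mu_{k+2}>1$.**

Let $P$ be the spectral projection of $A$ for $[0,1]$, and let $\mathcal N$ be its range. The spectrum of $A$ below $\mu_{k+2}$ consists of at most $k+1$ eigenvalues, counted with multiplicity. Hence
$$\dim\mathcal N\le k+1,$$
and $A\ge\mu$ on $\mathcal N^\perp$ for some $\mu>1$.

Define the flux operator
$$T:L^2(\Omega)\to L^2(\Omega)^d,\qquad Tf=DA^{-1}(1-P)f,$$
where the inverse is taken on $\mathcal N^\perp$ and the derivative is taken in $\Omega$. Then
$$\|Tf\|^2=\langle A^{-1}(1-P)f,(1-P)f\rangle, \tag{2}$$
so $\|T\|<1$.

**Lemma 1 (reciprocity).** *If $W=Tf$, then $\zeta\cdot\hat W(\zeta)=\widehat{(1-P)f}(\zeta)$ for all $\zeta\in\mathbb C^d$.*

*Proof.* Put $\varphi=A^{-1}(1-P)f$. By the definition of $A$,
$$\int_\Omega\nabla\varphi\cdot\nabla v=\int_\Omega\big((1-P)f\big)\,v\qquad\text{for all }v\in H^1(\Omega).$$
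Take $v=e^{-i\zeta\cdot x}$. ∎

For $\xi\in\mathbb C^d$ with $|\xi|\le1$, the operator $\xi\cdot T$ on $L^2(\Omega)$ has norm less than $1$. We may therefore define
$$E(\xi)=P(1-\xi\cdot T)^{-1}:L^2(\Omega)\to\mathcal N,\qquad n(\xi)=P\big(e^{i\bar\xi\cdot x}\big)\in\mathcal N .$$
Both depend continuously on $\xi$ in the closed unit ball.

Given $g\in L^2(\Omega)$, put $f=(1-\xi\cdot T)^{-1}g$ and $W=Tf$. Then $g=f-\xi\cdot W$ and $Pf=E(\xi)g$, so Lemma 1 gives
$$\hat g(\zeta)=\widehat{E(\xi)g}(\zeta)+(\zeta-\xi)\cdot\hat W(\zeta). \tag{3}$$
At $\zeta=\xi$ the flux term vanishes, and we obtain
$$\langle E(\xi)g,n(\xi)\rangle=\int_\Omega g\,e^{-i\xi\cdot x}\,dx . \tag{4}$$
This is the exact reciprocity property of the reduction. Taking $g=e^{i\bar\xi\cdot x}$ in (4) shows that $n(\xi)\ne0$.

## 3. An injectivity criterion

For $|\xi|\le1$ and $\eta\in\mathbb R^d$ put
$$\begin{aligned}s_\xi(\eta)&=|1-\xi\cdot\eta|^2-(1-|\xi|^2)(1-|\eta|^2)\\&=(1-|\xi|^2)\,|\eta-\xi|^2+|\bar\xi\cdot(\eta-\xi)|^2 .\end{aligned} \tag{5}$$
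To check the second equality, set $c=1-|\xi|^2$ and $y=\eta-\xi$, and substitute
$$1-\bar\xi\cdot\eta=c-\bar\xi\cdot y,\qquad 1-|\eta|^2=c-2\operatorname{Re}(\bar\xi\cdot y)-|y|^2 .$$
The first expression in (5) shows that $s_{\bar\xi}=s_\xi$. The second shows that $s_\xi>0$ almost everywhere.

**Lemma 2.** *Let $|\xi|\le1$ and $s=s_\xi(\eta)>0$. Let $w\in\mathbb C^d$ and $\gamma=(\eta-\xi)\cdot w$. Then*
$$|w|^2-|\eta\cdot w|^2\ \ge\ (1-|\eta|^2)\,\frac{|\gamma|^2}{s}.$$
*If equality holds, then $w-(\eta\cdot w)\eta$ is a multiple of $\eta-\bar\xi$.*

*Proof.* Put $v=(1-\bar\xi\cdot\eta)\,\eta-(1-|\eta|^2)\,\bar\xi$. Then $\eta\cdot v=|\eta|^2-\bar\xi\cdot\eta$, and hence
$$v-(\eta\cdot v)\eta=(1-|\eta|^2)(\eta-\bar\xi),\qquad(\eta-\xi)\cdot v=s. \tag{6}$$
Consider the Hermitian form $h(a,b)=a\cdot\bar b-(\eta\cdot a)(\eta\cdot\bar b)$. By (6),
$$h(a,v)=(1-|\eta|^2)\,(\eta-\xi)\cdot a\qquad\text{for all }a\in\mathbb C^d .$$

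Write $w=w_0+(\gamma/s)v$. Then $(\eta-\xi)\cdot w_0=0$, so $h(w_0,v)=0$ and $\eta\cdot w_0=\xi\cdot w_0$. Therefore
$$h(w,w)=\big(|w_0|^2-|\xi\cdot w_0|^2\big)+(1-|\eta|^2)\frac{|\gamma|^2}{s}.$$
The first bracket is nonnegative by Cauchy–Schwarz, which proves the inequality.

If that bracket vanishes and $w_0\neq0$, then $|\xi|=1$ and $w_0$ is a multiple of $\bar\xi$. This gives $\bar\xi\cdot(\eta-\xi)=0$, so $s=0$ by (5), a contradiction. Equality thus forces $w_0=0$, and the last claim follows from (6). ∎

Let $G(\zeta)$ be an $r\times r$ matrix of polynomials of degree at most one, and let $\xi^1,\dots,\xi^r\in\mathbb C^d$. We call $(G;\xi^1,\dots,\xi^r)$ **admissible** if there is $\xi$ with $|\xi|\le1$ such that every $\xi^j$ equals $\xi$ or $\bar\xi$, and

* **(a)** $G(\eta)^*G(\eta)=s_\xi(\eta)\,I$ for all $\eta\in\mathbb R^d$;
* **(b)** for each $j$, the $j$-th row of $G(\zeta)$ vanishes at $\zeta=\xi^j$.

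**Proposition 3.** *For admissible data, the linear map*
$$M:V^r\times\mathbb C^r\to\mathcal N^r,\qquad M(u,b)_j=E(\xi^j)\big(G(D)u\big)_j+b_j\,n(\xi^j),$$
*is injective.*

*Proof.* Suppose $M(u,b)=0$, and put $g=G(D)u\in L^2(\Omega)^r$. Then $\hat g=G\hat u$, so $\hat g_j(\xi^j)=0$ by (b). By (4), $E(\xi^j)g_j$ is orthogonal to the nonzero vector $n(\xi^j)$. Hence $b_j=0$ and $E(\xi^j)g_j=0$.

Put $f_j=(1-\xi^j\cdot T)^{-1}g_j$ and $W_j=Tf_j$. Then $Pf_j=0$, so Lemma 1 and (3) give
$$\hat f_j(\eta)=\eta\cdot\hat W_j(\eta),\qquad\hat g_j(\eta)=(\eta-\xi^j)\cdot\hat W_j(\eta).$$
Apply Lemma 2 for each $j$ and add. Since $s_{\xi^j}=s_\xi$, condition (a) gives, for almost every $\eta$,
$$\sum_j\big(|\hat W_j|^2-|\hat f_j|^2\big)\ge(1-|\eta|^2)\frac{|G\hat u|^2}{s_\xi}=(1-|\eta|^2)\,|\hat u|^2 .$$
Both sides are integrable. By Plancherel's theorem and (1),
$$\sum_j\big(\|Tf_j\|^2-\|f_j\|^2\big)\ \ge\ \int_{\mathbb R^d}(1-|\eta|^2)\,|\hat u|^2\,d\eta\ \ge\ 0. \tag{7}$$
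Since $\|T\|<1$, every $f_j$ vanishes. Thus $g=0$, and (a) gives $u=0$. ∎

For $\xi$ on the unit sphere $S^{2d-1}\subset\mathbb C^d$, define
$$\Sigma(\xi):V\times\mathbb C\to\mathcal N,\qquad\Sigma(\xi)(u,b)=E(\xi)(1-\bar\xi\cdot D)u+b\,n(\xi).$$

**Corollary 4.** *We have $\dim\mathcal N=k+1$. The maps $\Sigma(\xi)$, $\xi\in S^{2d-1}$, and all the maps $M$ of Proposition 3 are isomorphisms.*

*Proof.* For $|\xi|=1$, the scalar polynomial $G(\zeta)=1-\bar\xi\cdot\zeta$ vanishes at $\xi$ and satisfies $|G(\eta)|^2=s_\xi(\eta)$. So $\Sigma(\xi)$ is injective by Proposition 3, and $\dim\mathcal N\ge k+1$. Hence $\dim\mathcal N=k+1$, and all these injections act between spaces of equal dimension. ∎

Fix bases of $V$ and $\mathcal N$. Then $\Sigma$ is a continuous map $S^{2d-1}\to GL_{k+1}(\mathbb C)$.

## 4. Proof of Theorem A in the plane

For a real vector $p$ with $|p|\le1$, in any dimension, put
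$$\beta=\sqrt{1-|p|^2},\qquad B_p=\beta I+\frac{pp^{\mathsf T}}{1+\beta},\qquad X_p(\eta)=B_p(p-\eta).$$
The affine map $X_p$ depends continuously on $p$ in the closed ball, and $B_p^2=\beta^2I+pp^{\mathsf T}$. Using (5), we find
$$|X_p(\eta)|^2=s_p(\eta),\qquad X_p(p)=0,\qquad X_p(\eta)=(1-p\cdot\eta)\,p\ \ \text{ if }|p|=1. \tag{8}$$

Now let $d=2$ and $G_p=(X_p)_1+i(X_p)_2$. By (8), $(G_p;p)$ is admissible with $r=1$. Let $M_p$ be the corresponding matrix. By Corollary 4, $\det M_p$ is continuous and nowhere zero on the closed unit disc. Its winding number along the circle $|p|=1$ is therefore zero.

On that circle, (8) gives $M_p(u,b)=\Sigma(p)\big((p_1+ip_2)u,\,b\big)$. Hence
$$\det M_p=(p_1+ip_2)^k\,\det\Sigma(p).$$
The function $\det\Sigma$ is continuous and nowhere zero on the simply connected sphere $S^3\subset\mathbb C^2$. So it too has winding number zero along the real circle. It follows that $k=0$, a contradiction. ∎

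## 5. Proof of Theorem A in all dimensions

We replace $p_1+ip_2$ by the symbol of a Dirac operator. Identify $\mathbb R^{2m}$ with $\mathbb C^m$. Define real-linear maps $c_m$ from $\mathbb C^m$ to square matrices of size $2^{m-1}$ by
$$c_1(z)=z,\qquad c_m(y,z)=\begin{pmatrix}zI&-c_{m-1}(y)^*\\ c_{m-1}(y)&\bar zI\end{pmatrix}\quad(y\in\mathbb C^{m-1},\ z\in\mathbb C).$$
By induction, $c_m(w)^*c_m(w)=|w|^2I$ for all $w\in\mathbb C^m$.

**Bott's theorem** (see [1, 2]). *Let $GL_\infty(\mathbb C)$ be the direct limit of the groups $GL_N(\mathbb C)$ under $F\mapsto F\oplus1$. Then $\pi_{2m-1}(GL_\infty(\mathbb C))\cong\mathbb Z$. Block sum of maps induces addition, and $c_m|_{S^{2m-1}}$ represents a generator.*

Consequently, for $k\ge1$ and $l\ge0$, the map
$$w\mapsto c_m(w)^{\oplus k}\oplus I_l\qquad(w\in S^{2m-1}) \tag{9}$$
is not null-homotopic through invertible matrices.

From now on $m=\lceil d/2\rceil$ and $r=2^{m-1}$. Since $d\ge2$, we have $m<d$.

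**Lemma 5.** *There exist a compact convex set $\Theta\subset\mathbb R^{2m}$ with $0$ in its interior, a continuous family of admissible data $(G_\theta;\xi^1_\theta,\dots,\xi^r_\theta)$, $\theta\in\Theta$, and a homotopy equivalence $\nu:\partial\Theta\to S^{2m-1}$ with the following property. For $\theta\in\partial\Theta$, every $\xi^j_\theta$ has norm one, and*
$$G_\theta(\zeta)=\operatorname{diag}\big(1-\overline{\xi^j_\theta}\cdot\zeta\big)_{j=1}^r\ c_m(\nu(\theta)). \tag{10}$$

*Proof.* We define $G_\theta$ at real points $\eta$, where its entries are affine functions, and extend it to $\mathbb C^d$ as a polynomial.

*Even dimension, $d=2m$.* Let $\Theta$ be the closed unit ball of $\mathbb R^d$. For $p\in\Theta$ put $G_p(\eta)=c_m(X_p(\eta))$ and $\xi^j_p=p$, and on the boundary put $\nu(p)=p$. All the claims follow from (8).

*Odd dimension, $d=2m-1\ge3$.* Let
$$\Theta=\{(p,a)\in\mathbb R^{d-1}\times\mathbb C:\ |p|\le1,\ |a|\le1\}.$$
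For $\theta=(p,a)$ and $\eta=(\eta',t)\in\mathbb R^{d-1}\times\mathbb R$, put
$$\alpha=\sqrt{1-|a|^2},\qquad\beta=\sqrt{1-|p|^2},\qquad\xi=(p,\beta a),\qquad\ell=1-p\cdot\eta'.$$
Then $1-|\xi|^2=\alpha^2\beta^2$. So $|\xi|\le1$, with equality on $\partial\Theta$. Define
$$G_\theta(\eta)=c_m\big(\alpha X_p(\eta'),\,a\ell-\beta t\big)=\begin{pmatrix}(a\ell-\beta t)I&-\alpha\,c_{m-1}(X_p(\eta'))^*\\ \alpha\,c_{m-1}(X_p(\eta'))&(\bar a\ell-\beta t)I\end{pmatrix}.$$
Put $\xi^j_\theta=\xi$ for $j\le r/2$ and $\xi^j_\theta=\bar\xi$ for $j>r/2$.

To verify (a), use the two identities
$$|X_p(\eta')|^2=\ell^2-\beta^2(1-|\eta'|^2),\qquad|a\ell-\beta t|^2=|\ell-a\beta t|^2-\alpha^2(\ell^2-\beta^2t^2).$$
They give
$$\alpha^2|X_p(\eta')|^2+|a\ell-\beta t|^2=|1-\xi\cdot\eta|^2-\alpha^2\beta^2(1-|\eta|^2)=s_\xi(\eta).$$

To verify (b), note that the off-diagonal blocks depend only on $\eta'$ and vanish at $\eta'=p$. There $\ell=\beta^2$. So the upper diagonal block vanishes at $t=\beta a$ and the lower one at $t=\beta\bar a$.

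On $\partial\Theta$ put $\nu(p,a)=(\alpha p,a)$. This is a unit vector, and its Euclidean inner product with $\theta$ is $\alpha|p|^2+|a|^2>0$. Hence $\nu$ is homotopic to the radial homeomorphism $\theta\mapsto\theta/|\theta|$.

It remains to check (10) on the two faces of $\partial\Theta$.

* If $|p|=1$, then $\beta=0$ and $\xi=(p,0)$, and (8) gives $G_\theta=\ell\,c_m(\alpha p,a)$.
* If $|a|=1$, then $\alpha=0$, and the diagonal blocks are $a(1-\bar\xi\cdot\eta)I$ and $\bar a(1-\xi\cdot\eta)I$.

In both cases (10) holds. ∎

*Proof of Theorem A.* Let $M_\theta$ be the matrix of Proposition 3 for the data of Lemma 5. By Corollary 4, $\theta\mapsto M_\theta$ is a continuous map $\Theta\to GL_{r(k+1)}(\mathbb C)$. Its restriction to $\partial\Theta$ is therefore null-homotopic.

Identify $V^r\times\mathbb C^r$ with $(V\times\mathbb C)^r$. On $\partial\Theta$, formula (10) gives
$$M_\theta=\big(\Sigma(\xi^1_\theta)\oplus\dots\oplus\Sigma(\xi^r_\theta)\big)\,K(\nu(\theta)),\qquad\text{where }K(w)(u,b)=(c_m(w)u,\,b).$$

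Each map $\theta\mapsto\xi^j_\theta$ sends $\partial\Theta\cong S^{2m-1}$ into $S^{2d-1}$. It is null-homotopic because $m<d$. Since $\Sigma$ is invertible on all of $S^{2d-1}$, the first factor is null-homotopic through invertible matrices.

It follows that $K\circ\nu$ is null-homotopic, and hence so is $K|_{S^{2m-1}}$. But in a suitable basis $K$ is the map (9) with $l=r$. This contradiction proves that $\mu_{k+2}\le1=\lambda_k$. ∎

## 6. Proof of Theorem B

Let $\Omega$ be as in Theorem B. Keep the normalization $\lambda_k=1$, and suppose that $\mu_{k+2}\ge1$.

Now let $P$ be the spectral projection of $A$ for $[0,1)$. Its range $\mathcal N$ again has dimension at most $k+1$. The space $\mathcal K=\ker(A-1)$ is finite-dimensional. Define $T$ as before, so that Lemma 1 and (2) still hold. By (2), $T$ is compact and $\|Tf\|\le\|f\|$, with equality exactly when $f\in\mathcal K$.

The strict bound $\|T\|<1$ was used twice: to define $E(\xi)$, and after (7). Steps 1 and 2 replace these uses.

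**Step 1. The operator $1-\xi\cdot T$ is invertible for $|\xi|\le1$.**

By compactness it suffices to prove injectivity. Suppose $f=\xi\cdot Tf$ with $f\ne0$. Then $\|f\|\le|\xi|\,\|Tf\|\le\|f\|$, so equality holds throughout. Hence $f\in\mathcal K$, $|\xi|=1$ and $Tf=\bar\xi f$. Lemma 1 gives $(\bar\xi\cdot\zeta)\hat f=\hat f$, so $f=0$, a contradiction.

Thus $E(\xi)$ is again defined and continuous, and (3) and (4) hold.

**Step 2. Proposition 3 holds away from a finite set.**

Let $\chi$ be the indicator function of $\Omega$, and let $Q=\{\zeta\in\mathbb C^d:\zeta\cdot\zeta=1\}$. Since $d\ge2$, the hypersurface $Q$ is irreducible and lies in no hyperplane. Put
$$Z=\{\xi\in\mathbb C^d:\ |\xi|\le1,\ \ \hat\chi(\zeta-\bar\xi)=0\text{ for all }\zeta\in Q\}.$$
The sets $Q-\bar\xi$, $\xi\in Z$, are distinct irreducible components of the zero set of the nonzero entire function $\hat\chi$. They all meet the closed ball of radius $2$. The components of an analytic set form a locally finite family, so $Z$ is finite.

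We claim that Proposition 3 holds whenever no $\xi^j$ lies in $Z$. Its proof is unchanged up to (7). Each summand on the left of (7) is now nonpositive, so equality holds at every stage. Suppose some $f=f_j$ is nonzero, and write $W=W_j$ and $\xi=\xi^j$. We show that $\xi\in Z$.

Since $\|Tf\|=\|f\|$, we have $f\in\mathcal K$, and so $W=Df$ in $\Omega$. Form $R=W-Df$ on $\mathbb R^d$, now differentiating the zero extension of $f$ as a distribution. Then $R\in H^{-1}(\mathbb R^d)^d$ is supported on $\partial\Omega$.

By the equality case of Lemma 2, $\hat R=\hat W-(\eta\cdot\hat W)\eta$ is a multiple of $\eta-\bar\xi$ almost everywhere. This says that $e^{-i\bar\xi\cdot x}R$ is curl-free on $\mathbb R^d$. It therefore equals $D\rho$ for some distribution $\rho$. Since $\nabla\rho\in H^{-1}$, we have $\rho\in L^2_{\rm loc}$.

The function $\rho$ is constant on each of the connected open sets $\Omega$ and $\mathbb R^d\setminus\overline\Omega$, and $\partial\Omega$ has measure zero. Hence $R=\kappa\,e^{i\bar\xi\cdot x}D\chi$ for some constant $\kappa$. Computing $\zeta\cdot\hat R(\zeta)$ from both expressions for $R$ gives
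$$(1-\zeta\cdot\zeta)\,\hat f(\zeta)=\kappa\,(\zeta\cdot\zeta-\zeta\cdot\bar\xi)\,\hat\chi(\zeta-\bar\xi).$$
As $f\neq0$, we have $\kappa\ne0$. So $(1-\zeta\cdot\bar\xi)\,\hat\chi(\zeta-\bar\xi)$ vanishes on $Q$. The first factor is nonzero on a dense subset of $Q$, so $\xi\in Z$. This proves the claim.

If $Z$ is empty, Sections 4 and 5 now give a contradiction. If $d=2$ and $Z$ has no real point, Section 4 still does, because $S^3\setminus Z$ is simply connected.

We may thus assume that there is $\xi\in Z$, and that $\xi$ is real if $d=2$. We finish with pairs of plane waves, in the manner of [3, 4].

**Step 3. There are infinitely many disjoint pairs $\{\omega,\omega'\}$ of real unit vectors with $\hat\chi(\omega-\omega')=0$.**

Write $\bar\xi=p+i\tau$ with $p,\tau$ real. Choose $\sigma\in\mathbb R^d$ with
$$\sigma\cdot\tau=0,\qquad|\sigma|^2=1+|\tau|^2,\qquad\sigma\cdot p\ge0 .$$
Then $\sigma+i\tau\in Q$, so $y=\sigma-p$ is a real zero of $\hat\chi$. We have $y\neq0$ because $\hat\chi(0)\ne0$, and $|y|^2\le1+|\tau|^2+|p|^2\le2$. Every real $z\perp y$ with $|z|^2=1-|y|^2/4$ gives a suitable pair $\{z+y/2,\ z-y/2\}$.

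If $d\ge3$, there are infinitely many such $z$, and the resulting pairs are disjoint.

If $d=2$, then $\tau=0$. Also $|p|<1$, since otherwise $p\in Q$ and $\hat\chi(0)=0$. There are infinitely many choices of $\sigma$, hence infinitely many pairs. If a unit vector $\omega$ belongs to a pair arising from $y$, then $|y+p|=1$ and either $|y-\omega|=1$ or $|y+\omega|=1$. Since $|p|<1$, these equations have finitely many solutions $y$. So each $\omega$ belongs to finitely many pairs, and we can select infinitely many disjoint ones.

**Step 4. Conclusion.**

Exponentials with distinct frequencies are linearly independent on $\Omega$, and $V+\mathcal K$ is finite-dimensional. So for some pair from Step 3, the two-dimensional space
$$Y=\operatorname{span}\{e^{i\omega\cdot x},e^{i\omega'\cdot x}\}$$
meets $V+\mathcal K$ only in $0$.

Let $q(f,g)=\int_\Omega(\nabla f\cdot\nabla\bar g-f\bar g)$. For real unit vectors $\omega_1,\omega_2$,
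$$q(e^{i\omega_1\cdot x},e^{i\omega_2\cdot x})=(\omega_1\cdot\omega_2-1)\int_\Omega e^{i(\omega_1-\omega_2)\cdot x}\,dx .$$
Hence $q$ vanishes on $Y\times Y$. It also vanishes on $V\times Y$, because $V\subset H_0^1(\Omega)$ and the elements of $Y$ solve $-\Delta v=v$. By (1), $q(f,f)\le0$ on the $(k+2)$-dimensional space $V\oplus Y$.

This space contains some $f\ne0$ orthogonal to $\mathcal N$. Since $A\ge1$ on $\mathcal N^\perp$, we get $f\in\mathcal K$. The $Y$-component of $f$ then lies in $V+\mathcal K$, so it vanishes, and $f\in V\cap\mathcal K$.

Therefore $Tf=Df$ and $\widehat{Df}=\zeta\hat f$. Lemma 1 gives $(\zeta\cdot\zeta)\hat f=\hat f$, so $f=0$. This contradiction proves Theorem B. ∎
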